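\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\begin{document}

\title{Analytic twists of $\mathrm{GL}_n\times \mathrm{GL}_n$ automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\sigma$ be cusp forms of full level on $\mathrm{GL}_n$. We estimate smooth sums of their Rankin--Selberg coefficients, with a saving that grows linearly in $n$ and with no genericity or temperedness assumption. In the $t$-aspect we obtain
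\[
L(1/2+it,\pi\times\widetilde\sigma)\ll_{\pi,\sigma,\eps}(1+|t|)^{n^2/4-n/12+\eps}.
\]
The estimate is uniform in the archimedean parameters, and for parameters of size $T$ it stays subconvex when the conductor drops by any power below $T^{n/9}$. For $n\ge 8$ it improves the Friedlander--Iwaniec bound for partial sums of the coefficients, without the Ramanujan--Petersson conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda(m)$ be the coefficients of an automorphic $L$-function of degree $d$, let $\varphi$ be a smooth real function, and let $t$ be large. One expects a power saving in the sum
\begin{equation}\label{twist}
\sum_{m\ge1}\lambda(m)\,e\!\left(t\varphi\Big(\frac mN\Big)\right)V\Big(\frac mN\Big).
\end{equation}
When $\varphi$ is a logarithm and $N$ is near $t^{d/2}$, this is the subconvexity problem in the $t$-aspect. When $\varphi(x)=x^{1/d}$, the sum controls the partial sums of $\lambda(m)$. We recall the results closest to ours.

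$\bullet$ For $d=1$ and $N\le t^{1/2}$, the methods of Weyl and van der Corput give the bound $t^{1/6}N^{1/2}$ for nondegenerate phases. For $d=2$, Jutila \cite{Ju} obtained $t^{1/3}N^{1/2+\eps}$.

$\bullet$ Munshi \cite{Mu1,Mu2} proved $t$-aspect subconvexity for $\mathrm{GL}_3$ and $\mathrm{GL}_3\times\mathrm{GL}_2$. In the second case Lin and Sun \cite{LS} reached the exponent $3/2-3/20$ and treated other phases. Under the Ramanujan--Petersson conjecture they then improved the bound of Friedlander and Iwaniec \cite{FI} for partial sums.

$\bullet$ For $\mathrm{GL}_2\times\mathrm{GL}_2$, the exponent $5/6$ is implicit in the work of Bernstein and Reznikov \cite{BR}. Blomer, Jana and Nelson \cite{BJN} lowered it to $2/3$. See \cite{Wa} for two varying forms.

$\bullet$ In arbitrary rank, Nelson \cite{Ne} proved subconvexity for standard $L$-functions on $\mathrm{GL}_n$, saving about $1/(6n^4)$ in the exponent of $t$. Yang \cite{Ya} treated $\mathrm{GL}_{n+1}\times\mathrm{GL}_n$. Both papers amplify a period for the pair $(\mathrm{GL}_{n+1},\mathrm{GL}_n)$.

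Our subject is the case of two forms of equal rank. For general forms and $n\ge3$, the best published bound that we know of is the logarithmic saving of Soundararajan and Thorner \cite{ST}.

Fix $n\ge2$. Throughout, $\pi$ and $\sigma$ are unitary cuspidal automorphic representations of $\mathrm{GL}_n$ over $\mathbb{Q}$, unramified at every prime. Write
\[
L(s,\pi\times\widetilde\sigma)=\sum_{m\ge1}\lambda_{\pi\times\widetilde\sigma}(m)m^{-s}.
\]
Let $(\mu_1,\dots,\mu_n)$ and $(\mu_1',\dots,\mu_n')$ be the infinitesimal characters of $\pi_\infty$ and $\sigma_\infty$, and let $T\ge2$ be an upper bound for all $|\mu_j|$ and $|\mu_k'|$. Put
\[
C=\prod_{j,k}\big(1+|\mu_j-\mu_k'|\big),\qquad \DD=\frac{T^{n^2}}{C},\qquad \kappa=\frac{n^2}{4}-\frac{n}{12}.
\]
Up to constants $C$ is the analytic conductor, so $\DD\gg1$ measures how far the conductor drops.

\begin{theorem}\label{main}
Let $V$ be smooth and supported in $[1,2]$, with $V^{(j)}\ll_j\triangle^j$ for $j\geq0$, where $1\le\triangle\le T^{1/3-\eps}$. For $1\le N\le T^{n^2}$ we have
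\[
\mathscr{S}(N):=\sum_{m\ge1}\lambda_{\pi\times\widetilde\sigma}(m)V\Big(\frac mN\Big)
\ll T^{\kappa+\eps}\,\DD^{1/2}N^{1/2}\Big(1+\frac{N}{T^{n^2/2}}\Big)\|V\|_2+T^{-A}.
\]
The implied constant does not depend on $\pi$ or $\sigma$.
\end{theorem}

\begin{remark}
(1) The numbers $\mu_j$ need not be separated from one another, and neither need the $\mu_k'$. This matters for the $t$-aspect, which is the most degenerate case: there all the $\mu_j$ lie in one bounded cluster and all the $\mu_k'$ in another. Lemma \ref{lem:lattice} is what allows such clusters at no cost.

(2) We have $\kappa=n(n-1)/4+n/6$. The second term is the Weyl exponent for a Dedekind zeta function of degree $n$ (see \cite{HB}). Section \ref{outline} explains why it appears.
\end{remark}

\begin{corollary}\label{cor:t}
For fixed $\pi,\sigma$ and $|t|\ge2$ we have
\[
L(1/2+it,\pi\times\widetilde\sigma)\ll_{\pi,\sigma,\eps}|t|^{n^2/4-n/12+\eps}
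\]
and
\[
\int_{|y-t|\le|t|^{1/3}}|L(1/2+iy,\pi\times\widetilde\sigma)|^2\,\mathrm{d}y\ll_{\pi,\sigma,\eps}|t|^{2\kappa+\eps}.
\]
\end{corollary}

The convexity exponent is $n^2/4$. For $\mathrm{GL}_3\times\mathrm{GL}_3$ we replace $9/4$ by $2$. For $n=2$ we recover the exponent $5/6$ of \cite{BR}, which is weaker than \cite{BJN}. Both forms may also vary.

\begin{corollary}\label{cor:uniform}
Uniformly in $\pi$ and $\sigma$,
\[
L(1/2,\pi\times\widetilde\sigma)\ll_{n,\eps}T^{\kappa+\eps}\DD^{1/2}.
\]
This is $\ll C^{1/4-1/(12n)+\eps}$ when $\DD\ll1$. It is subconvex whenever $C\ge T^{n^2-n/9+\delta}$ for a fixed $\delta>0$.
\end{corollary}

For general phases we obtain the following. At $N=t^{n^2/2}$ it is nontrivial for $n\ge5$.

\begin{corollary}\label{cor:twist}
Fix $\pi$, $\sigma$, a smooth $V$ supported in $[1,2]$, and a smooth real $\varphi$ with $\varphi'\neq0$ on $[1,2]$. For $t\ge 2$ and $1\le N\le t^{n^2}$, the sum \eqref{twist} with $\lambda=\lambda_{\pi\times\widetilde\sigma}$ is $O(t^{\kappa+1/3+\eps}N^{1/2})$.
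\end{corollary}

We turn to partial sums. The method of Landau, in the form given in \cite{FI}, yields the error term $x^{(d-1)/(d+1)+\eps}$ in degree $d$. For $d=n^2$ this exponent is $1-6/(3n^2+3)$. Let $\mathcal{M}(x)$ be the residue of $L(s,\pi\times\widetilde\sigma)x^s/s$ on the line $\operatorname{Re}s=1$, or $0$ if there is no pole.

\begin{corollary}\label{cor:sum}
Unconditionally,
\[
\sum_{m\le x}\lambda_{\pi\times\widetilde\sigma}(m)=\mathcal{M}(x)+O_{\pi,\sigma,\eps}\Big(x^{1-\frac{6}{3n^2-n+10}+\eps}\Big).
\]
\end{corollary}

\begin{remark}
This improves the classical exponent for every $n\ge8$. The case $\sigma=\pi$ is the Rankin--Selberg problem for $\mathrm{GL}_n$, whose case $n=2$ was solved by Huang \cite{Hu}. Our method does not improve the exponent $(d-1)/(d+1)$ for the standard $L$-function of a general cusp form on $\mathrm{GL}_d$.
\end{remark}

Section \ref{outline} sketches the argument and Section \ref{review} collects the automorphic input. Theorem \ref{main} is proved in Section \ref{proof}, subject to two lemmas established in Section \ref{lemmas}. The corollaries are deduced in Section \ref{cors}, and the appendix lists the facts about lattices that we use.

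\medskip
\noindent{\bf Notation.} We write $e(x)=e^{2\pi ix}$. The number $\eps>0$ is small and $A$ is large, and both may change from line to line. Implied constants may depend on $n$, $\eps$, $A$, on orders of differentiation and on fixed cutoff functions.

\section{Outline of the proof}\label{outline}

This section is informal. By Rankin--Selberg theory, $\mathscr{S}(N)$ is a period
\[
\int f(g)\overline{f'(g)}\sum_{x\in\Z^n\setminus\{0\}}\Phi(xg/R)\,\mathrm{d}g,\qquad R^n\asymp \frac{N}{T^{n(n-1)/2}},
\]
with $f\in\pi$ and $f'\in\sigma$. Following Nelson and Venkatesh \cite{NV} and Nelson \cite{Ne}, we take $f$ and $f'$ microlocalized at two companion matrices $\tau$ and $\tau'$. Taking last rows identifies the commutative algebra $\A=\R[\tau]$ with $\R^n$.

The first step is to make the support of $\Phi$ large. We decompose $f$ into approximate eigenvectors for the centralizer of $\tau'$. The local integral then behaves like a character of $\A^\times$ on a ball of radius $T^{-1/3}$. For $n=2$ this is the scale found in \cite{BR}. We choose $\Phi$ to cancel that character. The sum over $x$ becomes an $n$-dimensional quadratic exponential sum of side $M=RT^{-1/3}$. Square-root cancellation would give
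\[
\mathscr{S}(N)\ll NM^{-n/2}\asymp N^{1/2}T^{n(n-1)/4+n/6}.
\]

Such cancellation fails for some lattices $\Z^ng$, and we know little about how $|f|^2$ is distributed. The second step is therefore to average over the centralizer of $\tau$, an idea used in \cite{NV}. We arrange that the density $|f|^2$ stays fixed while the quadratic form runs through an $n$-parameter family.

The third step proves square-root cancellation on average over this family, for every lattice. In the $t$-aspect $\A$ is close to $\R[x]/(x^n)$, and multiplication by an element of $\A$ can have many small singular values. We use instead the height function of Eskin, Margulis and Mozes \cite{EMM}, which was applied to theta sums in \cite{BGHM}. The estimate it requires, Lemma \ref{lem:linear}, rests on a simple fact: polynomials of small degree multiply in $\A$ as they do in $\R[x]$.

\section{A review of automorphic forms}\label{review}

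\subsection{Whittaker and Kirillov models}

Put $G=\mathrm{GL}_n(\R)$ and $\Gamma=\mathrm{GL}_n(\Z)$. Vectors are rows, with standard basis $e_1,\dots,e_n$. Let $P\subset G$ be the stabilizer of $e_n$, and let $U$ be the group of upper unitriangular matrices. The Lie algebras of $G$ and $P$ are $\mathfrak g$ and $\mathfrak p$. Let $\WW(\pi)$ be the Whittaker model of the smooth vectors of $\pi_\infty$ for the character
\[
\psi(v)=\exp\Big(iT\sum_{j<n}v_{j,j+1}\Big),\qquad v\in U.
\]
We use two facts, which hold equally for $\sigma$.

(K1) The inner product $(W_1,W_2)=\int_{U\backslash P}W_1\overline{W_2}\,\mathrm{d}p$, with $\mathrm{d}p$ right invariant, converges on $\WW(\pi)$ and is $G$-invariant \cite{JS,Ba}. We write $\|\cdot\|$ for its norm.

(K2) Restriction to $P$ is injective on $\WW(\pi)$. Its image contains every smooth $(U,\psi)$-equivariant function that is compactly supported modulo $U$ (see \cite{JS} and \cite[Proposition 5]{Ja}).

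\subsection{The Rankin--Selberg integral}

We abbreviate $\lambda=\lambda_{\pi\times\widetilde\sigma}$. The expression of $\lambda$ through Fourier coefficients gives
\begin{equation}\label{CS}
2|\lambda(m)|\le\lambda_{\pi\times\widetilde\pi}(m)+\lambda_{\sigma\times\widetilde\sigma}(m).
\end{equation}
Li \cite{Li} proved that $(s-1)L(s,\pi\times\widetilde\pi)\ll T^\eps$ for $1\le s\le2$. Hence
\begin{equation}\label{RS}
\sum_{m\le y}\lambda_{\pi\times\widetilde\pi}(m)\ll T^\eps y\qquad(y>0).
\end{equation}
Indeed, this follows by positivity when $y\le T^A$, and by a contour shift for larger $y$.

For $\Phi\in C_c^\infty(\R^n)$ let $\theta_\Phi(g)=\sum_{x\in\Z^n\setminus\{0\}}\Phi(xg)$. Put $T_0=(T/2\pi)^{n(n-1)/2}$, and let $g_x\in G$ be any matrix with last row $x$.

\begin{lemma}\label{lem:unfold}
There are continuous $G$-equivariant maps $W\mapsto f_W$ from $\WW(\pi)$ and $\WW(\sigma)$ to cusp forms on $\Gamma\backslash G$ such that, for $W\in\WW(\pi)$, $W'\in\WW(\sigma)$ and $F\in C_c^\infty(0,\infty)$,
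\begin{multline*}
\int_{\Gamma\backslash G}f_W(g)\overline{f_{W'}(g)}\,\theta_\Phi(g)F(|\det g|)|\det g|\,\mathrm{d}g\\
=\sum_{m\ge1}\frac{\lambda(m)}{m}\int_{\R^n}\Phi(x)\int_{U\backslash P}W(pg_x)\overline{W'(pg_x)}F\Big(\frac{T_0|\det pg_x|}{m}\Big)\mathrm{d}p\,\mathrm{d}x.
\end{multline*}
The same holds for the pairs $(\pi,\pi)$ and $(\sigma,\sigma)$.
\end{lemma}

\begin{proof}
For the standard additive character and $\operatorname{Re}s$ large, the unfolding in \cite[\S4]{JS} reads
\[
\int_{\Gamma\backslash G}f_W\overline{f_{W'}}\theta_\Phi|\det g|^s\mathrm{d}g=L(s,\pi\times\widetilde\sigma)\int_{U\backslash G}W(g)\overline{W'(g)}\Phi(e_ng)|\det g|^s\mathrm{d}g,
\]
with suitably normalized measures. Apply Mellin inversion to $yF(y)$, and use $|\det g|\,\mathrm{d}g=\mathrm{d}p\,\mathrm{d}x$ for $g=pg_x$. One passes to $\psi$ by left translation by $\operatorname{diag}((T/2\pi)^{n-1},\dots,1)\in P$, which has determinant $T_0$. This multiplies $\mathrm{d}p$ by a constant, which we absorb into the maps $W\mapsto f_W$.
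\end{proof}

Let $\Lambda_g=\Z^ng$, and let $\NN(\Lambda)$ be the number of points of a lattice $\Lambda$ in the unit ball. Let $\mathcal X$ denote any fixed set of the form $\{g\in\Gamma\backslash G:|\det g|\asymp1\}$. By Minkowski's theorem there is a fixed $\Phi\ge0$ with $\theta_\Phi(g)\gg\NN(\Lambda_g)$ on $\mathcal X$. So Lemma \ref{lem:unfold}, (K1) and \eqref{RS} give
\begin{equation}\label{mass}
\int_{\mathcal X}|f_W(g)|^2\NN(\Lambda_g)\,\mathrm{d}g\ll T^\eps\|W\|^2
\end{equation}
for every $W$ in $\WW(\pi)$ or $\WW(\sigma)$.

\section{Proof of the main theorem}\label{proof}

We may assume that $T$ is large. Put
\[
\omega=T^{-1/3},\qquad R=(N/T_0)^{1/n},\qquad M=\omega R .
\]
Fourier inversion gives $\|V\|_\infty\ll T^{1/6}\|V\|_2+T^{-A}$. For $N\le T_0$ the theorem therefore follows from \eqref{CS} and \eqref{RS}. From now on $R\ge1$.

\subsection{Two companion matrices}

Since $\pi_\infty$ is unitary, the polynomial $\chi(x)=\prod_j(x-\mu_j/(iT))$ has real coefficients, and they are bounded. Let $\tau$ be its companion matrix, with ones on the subdiagonal and all other nonzero entries in the last column. Thus
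\begin{equation}\label{comp}
e_j\tau=e_{j-1}+\tau_{jn}e_n\qquad(2\le j\le n).
\end{equation}
Define $\chi'$ and $\tau'$ in the same way from $\sigma$, and put $\A=\R[\tau]$ and $\A'=\R[\tau']$.

By \eqref{comp}, the map $a\mapsto e_na$ is an isomorphism from either algebra onto $\R^n$, and it is bounded with bounded inverse. We use it to transfer the Euclidean norm and measure, and we identify $\A$ with $\R^n$. The right action of $\A$ on $\R^n$ is then multiplication in $\A$. For $a\in\A$ let $a'\in\A'$ be the element with the same last row, so that $a-a'\in\mathfrak p$.

Let $\langle a\rangle$ be the $(n,1)$ entry of $a\in\A$, which is also its coefficient of $\tau^{n-1}$. In the basis $1,\tau,\dots,\tau^{n-1}$, the form $\langle ab\rangle$ has an anti-triangular matrix with antidiagonal entries $1$. So it is uniformly nondegenerate.

The matrix $\tau-\tau'$ vanishes outside its last column, and that column is the first column of $\gamma:=\chi'(\tau)\in\A$. Hence
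\begin{equation}\label{diff}
\tr(\tau a)-\tr(\tau'a)=\langle\gamma a\rangle\qquad(a\in\A).
\end{equation}

\subsection{Localized vectors}

For $X\in\mathfrak g$ define
\[
D_X^\pi=\frac{\pi(X)}{iT}-\tr(\tau X),\qquad D_X^\sigma=\frac{\sigma(X)}{iT}-\tr(\tau'X).
\]
For $X\in\mathfrak p$ these restrict to the same operator $D_X$ on functions on $P$. We call a smooth $(U,\psi)$-equivariant function $W$ on $P$ \emph{$P$-localized} if
\[
\|D_{X_1}\cdots D_{X_k}W\|\ll_k\omega^k
\]
for all $k\ge0$ and all $X_j$ in the unit ball of $\mathfrak p$. We call $W\in\WW(\pi)$ \emph{$\pi$-localized} if the same holds for the operators $D^\pi_X$ with $X\in\mathfrak g$, and similarly for $\sigma$. These are properties of families, with uniform constants.

We have $D_X^\pi\pi(g)=\pi(g)\big(D^\pi_{g^{-1}Xg}+\tr((g\tau g^{-1}-\tau)X)\big)$. So $\pi(g)$ preserves the class of $\pi$-localized vectors whenever $g^{\pm1}\ll1$ and $g\tau g^{-1}=\tau+O(\omega)$.

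Write $p\in P$ as $vyk$ with $v\in U$, $y$ positive diagonal and $k$ orthogonal, and put $d(p)=\min(1,\|yk-1\|)$. Fix $\vartheta\in C_c^\infty(U\backslash P)$ with $0\le\vartheta\le1$, equal to $1$ near the base point and with small support.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item If $W$ is $P$-localized, then $\|d^kW\|\ll_k\omega^k$ for all $k\geq 0$.
\item If $W$ is $P$-localized, then $\vartheta W$ is the restriction of a $\pi$-localized vector, and also of a $\sigma$-localized vector.
\item There is a $\pi$-localized vector $W_0$ with $\|W_0\|=1$.
\item If $W$ is $\pi$-localized, then $\|D_a^\pi W\|\ll\omega^2|a|$ for $a\in\A$. The same holds for $\sigma$ and $\A'$.
\end{enumerate}
\end{lemma}

The proof is given in Section \ref{lemmas}.

\subsection{Choice of test vectors}

Let $u\in\A$ be close to $1$. Later we will average over $u$, in such a way that $u^2$ is uniformly distributed in a small fixed ball around $1$.

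Let $\rho(b)=\omega^{-n/2}\rho_0(b/\omega)$, where $\rho_0\in C_c^\infty(\A')$ is fixed and real with $\|\rho_0\|_2=1$. For each real linear form $\nu$ on $\A'$ put
\[
W_\nu=\int_{\A'}\rho(b)\exp\big(-iT\tr(\tau b)-i\nu(b)\big)\,\pi(e^bu^{-1})W_0\,\mathrm{d}b .
\]
Let $W_\nu'\in\WW(\sigma)$ be the vector whose restriction to $P$ is $\vartheta W_\nu$.

Let $\mathrm{d}\nu$ be the Plancherel measure. For a family $Z_\nu$ of functions on $P$, write $Z_\nu=O_*(B)$ if $\int\|Z_\nu\|^2\mathrm{d}\nu\ll B^2$. Plancherel's theorem gives
\begin{equation}\label{planch}
\int|\ell(W_\nu)|^2\,\mathrm{d}\nu=\int\rho(b)^2\,|\ell(\pi(e^bu^{-1})W_0)|^2\,\mathrm{d}b
\end{equation}
for every continuous linear functional $\ell$ on $\WW(\pi)$. The vectors on the right are $\pi$-localized of norm $1$. So $\int\|W_\nu\|^2\mathrm{d}\nu=1$, and the bounds of Lemma \ref{lem:local} hold for $W_\nu$ and $W_\nu'$ in the sense of $O_*$. In particular, for $a\in\A$ and $b\in\A'$ of norm $O(1)$,
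\begin{equation}\label{est1}
W_\nu-W_\nu'=O_*(\omega),\qquad D_a^\pi W_\nu=O_*(\omega^2),\qquad D_b^\sigma W_\nu'=O_*(\omega^2).
\end{equation}

Since $\A'$ is commutative, integration by parts shows that $(D_b^\pi-\nu(b)/T)W_\nu$ is given by the integral defining $W_\nu$, with $\rho$ replaced by $-\partial_b\rho/(iT)$. As $1/(T\omega)=\omega^2$, we get
\begin{equation}\label{est2}
\big(D_b^\pi-\nu(b)/T\big)W_\nu=O_*(\omega^2),\qquad\text{and hence}\qquad|\nu|\,W_\nu=O_*(T\omega).
\end{equation}

Now put $Y=a-a'\in\mathfrak p$. By \eqref{est1} and \eqref{est2} we have $(D_Y+\nu(a')/T)W_\nu=O_*(\omega^2)$. The commutator of $D_Y$ with $\vartheta$ is $O(1/T)$, so the same holds for $W_\nu'$. Since $D_a^\sigma=D_Y+D^\sigma_{a'}$, we conclude that
\begin{equation}\label{est3}
\big(D_a^\sigma+\nu(a')/T\big)W_\nu'=O_*(\omega^2).
\end{equation}

\subsection{The local integral}

Let $\eta=c_0\omega$, where $c_0$ is a small constant. Let $l\in\A$ with $l\ll\eta$. We integrate \eqref{est1} and \eqref{est3} along the unitary one-parameter groups generated by $l$. Since $T\omega^2\eta=c_0$, this gives
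\begin{align*}
\pi(e^l)W_\nu&=\exp\big(iT\tr(\tau l)\big)W_\nu+O_*(c_0),\\
\sigma(e^l)W_\nu'&=\exp\big(iT\tr(\tau'l)-i\nu(l')\big)W_\nu'+O_*(c_0).
\end{align*}
Fix a smooth $w\ge0$, supported in the unit ball of $\A$, with integral $1$. Define $\Phi_\nu$ on $\A=\R^n$ by
\[
\Phi_\nu(1+a)=w(a/\eta)\exp\Big(-iT\big\langle\gamma(a-a^2/2)\big\rangle-i\nu(a')\Big).
\]
For $|a|\le\eta$ take $l=\log(1+a)=a-a^2/2+O(\eta^3)$. By \eqref{diff}, the phases cancel up to $O(T\eta^3+|\nu|\eta^2)$. Using \eqref{est1} and the second bound in \eqref{est2}, we obtain
\begin{equation}\label{local}
\int\Phi_\nu(1+a)\big(\pi(1+a)W_\nu,\sigma(1+a)W_\nu'\big)\,\mathrm{d}\nu=w(a/\eta)\big(1+O(c_0+\omega)\big).
\end{equation}
We fix $c_0$ so that the error term is at most $1/2$ in absolute value.

Define a complex measure $\mu$ on $(0,\infty)$ by
\begin{multline*}
\int F\,\mathrm{d}\mu=\eta^{-n}\int\!\!\int_{\A}\Phi_\nu(1+a)\int_{U\backslash P}W_\nu(p(1+a))\overline{W_\nu'(p(1+a))}\\
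\times F\big(|\det p(1+a)|\big)\,\mathrm{d}p\,\mathrm{d}a\,\mathrm{d}\nu .
\end{multline*}
Its total variation is at most $1$ by Cauchy--Schwarz, and $|\int\mathrm{d}\mu|\ge1/2$ by \eqref{local}.

Let $\delta=\omega T^{\eps/2}$, with $\eps$ as in the hypothesis on $\triangle$. Let $\mu^\flat$ be the restriction of $\mu$ to $|\log z|\le\delta$. The operator $\pi(1+a)$ preserves $\pi$-localized vectors, so Lemma \ref{lem:local}(1) shows that $\mu-\mu^\flat$ has total variation $O(T^{-A})$.

\subsection{Reduction to a period}

Put $V_0(y)=V(1/y)/y$ and $m_0=\int\mathrm{d}\mu^\flat$. Define the operator $\mathcal KF(y)=m_0^{-1}\int F(yz)\,\mathrm{d}\mu^\flat(z)$. For a large fixed $J$ let
\[
F=m_0^{-1}\sum_{0\le j<J}(1-\mathcal K)^jV_0 .
\]
Then $F$ is smooth and supported in $[1/4,2]$, with $\|F\|_\infty\ll1$ and $\|F\|_2\ll\|V\|_2$. Moreover
\[
\int F(yz)\,\mathrm{d}\mu^\flat(z)=V_0(y)-(1-\mathcal K)^JV_0(y),
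\]
and the last term is $O((\delta\triangle)^J)=O(T^{-A})$.

Let $\theta_\nu(g)=\sum_{x\in\Lambda_g}\Phi_\nu(x/R)$ and
\[
I_u=\int\!\!\int_{\Gamma\backslash G}f_{W_\nu}(g)\overline{f_{W_\nu'}(g)}\,\theta_\nu(g)F(|\det g|)|\det g|\,\mathrm{d}g\,\mathrm{d}\nu .
\]
Apply Lemma \ref{lem:unfold} with $g_x=R(1+a)$. The central characters contribute a constant of modulus $1$, so
\[
|I_u|=(\eta R)^n\Big|\sum_m\frac{\lambda(m)}m\int F\Big(\frac{Nz}m\Big)\mathrm{d}\mu(z)\Big| .
\]
Together with \eqref{CS} and \eqref{RS}, this shows that for every $u$
\begin{equation}\label{period}
\mathscr S(N)\ll NM^{-n}|I_u|+T^{-A}.
\end{equation}

\subsection{Application of the Poisson summation}

For a lattice $\Lambda\subset\A$ let $\Lambda^*$ be its dual under the form $\langle ab\rangle$. Put $\LL_g=\Lambda_g\times\Lambda_g^*$, a lattice of covolume $1$ in $\A^2$. For $s\in\A$ and $M\ge1$ define
\[
\su_s(h,k)=(h,k-sh),\qquad\sg_M(h,k)=(h/M,Mk).
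\]
These maps satisfy $\sg_M\su_s=\su_{M^2s}\sg_M$. The following estimate is proved in Section \ref{lemmas}.

\begin{lemma}\label{lem:lattice}
For every lattice $\LL\subset\A^2$ of covolume $1$ and every $M\ge1$,
\[
\int_{|s|\le1}\NN(\sg_M\su_s\LL)\,\mathrm{d}s\ll M^\eps\NN(\LL),
\]
uniformly in $\chi$.
\end{lemma}

We deduce a mean square bound for the theta sums. Write $\operatorname{avg}_u$ for the average over $u$.

\begin{lemma}\label{lem:theta}
There is a function $\Theta\ge0$ on $\mathcal X$ such that $|\theta_\nu(gz)|^2\ll\Theta(g)$ for all $\nu$ and all $z\in G$ with $z=1+O(\omega)$, and
\[
\operatorname{avg}_u\Theta(gu)\ll T^\eps\,\DD\Big(1+\frac{N^2}{T^{n^2}}\Big)M^n\NN(\Lambda_g)^2 .
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:app} throughout.

\textit{Case 1}: $M<1$. Take
\[
\Theta(g)=\NN(\Lambda_g)\,\#\{x\in\Lambda_g:|x-R|\le c_1M\}
\]
with $c_1$ a large constant. The first assertion is then the trivial bound. The condition $|xu-R|\le c_1M$ forces $x/R$ to be a unit of $\A$ that is bounded with bounded inverse. For a given $x$, it therefore confines $u$ to a ball of radius $O(\omega)$. There are $O(R^n\NN(\Lambda_g))$ relevant points $x$, and the second assertion follows.

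\textit{Case 2}: $M\ge1$. Put $\beta=T/(2\pi R^2)$. The function $\Phi_\nu(x/R)$ is a bump function of radius $\asymp M$, times $e(\beta\langle\gamma x^2\rangle/2)$, times a linear phase. We open $|\theta_\nu(g)|^2$, call the two variables $x+h$ and $x$, and apply Poisson summation in $x$. The linear phase drops out, and we get
\[
|\theta_\nu(g)|^2\ll M^n\sum_{\substack{h\in\Lambda_g\\h\ll M}}\ \sum_{k\in\Lambda_g^*}\big(1+M|k-\beta\gamma h|\big)^{-A}\ll M^n\NN(\sg_M\su_{\beta\gamma}\LL_g)=:\Theta(g).
\]
Replacing $g$ by $gz$ moves $\LL_g$ by a block diagonal map of the form $1+O(\omega)$. Its conjugate by $\sg_M\su_{\beta\gamma}$ has the same diagonal blocks, and its one off-diagonal block is $O(M^2\beta\omega)=O(1)$. So $\Theta(gz)\asymp\Theta(g)$, which proves the first assertion.

Choose $y\in[0,1]$ such that $|\mu_j-\mu_k'+iy|\gg1+|\mu_j-\mu_k'|$ for all $j,k$, and put $\gamma_1=\chi'(\tau+y/T)$. Then $|\det\gamma_1|\gg1/\DD$. Since $M^2\beta(\gamma-\gamma_1)\ll1$, replacing $\gamma$ by $\gamma_1$ changes $\Theta$ by a bounded factor.

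The lattice $\LL_{gu}$ is the image of $\LL_g$ under the bounded map $\tilde u(h,k)=(uh,u^{-1}k)$. This map commutes with $\sg_M$, and $\su_s\tilde u=\tilde u\su_{su^2}$. Hence
\[
\Theta(gu)\asymp M^n\NN(\sg_M\su_s\LL_g),\qquad s=\beta\gamma_1u^2 .
\]
The variable $s$ has density $O(\beta^{-n}\DD)$, and its range is covered by $O(1+\beta^n)$ unit balls. If $s_0$ is the centre of such a ball, then counting first $h$ and then $k$ gives
\[
\NN(\su_{s_0}\LL_g)\ll\NN(\Lambda_g)\NN(\Lambda_g^*)\ll\NN(\Lambda_g)^2.
\]
We apply Lemma \ref{lem:lattice} to each lattice $\su_{s_0}\LL_g$. Since $\beta^{-n}\asymp N^2/T^{n^2}$, the second assertion follows.
\end{proof}

\subsection{Completion of the proof}

By Cauchy--Schwarz, $|I_u|^2\ll J_uJ_u'$, where
\begin{align*}
J_u&=\int\!\!\int_{\mathcal X}|f_{W_\nu}(g)|^2\frac{|\theta_\nu(g)|^2}{\NN(\Lambda_g)}\,\mathrm{d}g\,\mathrm{d}\nu,\\
J_u'&=\int\!\!\int_{\mathcal X}|f_{W_\nu'}(g)|^2\NN(\Lambda_g)\,|F(|\det g|)|^2\,\mathrm{d}g\,\mathrm{d}\nu .
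\end{align*}
The function $|f_{W_\nu'}|$ is invariant under scalars, and $\NN(\Lambda_g)$ changes by a bounded factor under bounded scalings. So we can integrate over the determinant separately, and \eqref{mass} gives $J_u'\ll T^\eps\|V\|_2^2$.

In $J_u$ we replace $|\theta_\nu|$ by its supremum over $\nu$. By \eqref{planch},
\[
\int|f_{W_\nu}(g)|^2\,\mathrm{d}\nu=\int\rho(b)^2|f_{W_0}(ge^bu^{-1})|^2\,\mathrm{d}b .
\]
We substitute $g\to gue^{-b}$. After enlarging $\mathcal X$, the first part of Lemma \ref{lem:theta} yields
\[
J_u\ll\int_{\mathcal X}|f_{W_0}(g)|^2\frac{\Theta(gu)}{\NN(\Lambda_g)}\,\mathrm{d}g .
\]
The form $f_{W_0}$ does not depend on $u$. So the second part of Lemma \ref{lem:theta} and \eqref{mass} give
\[
\operatorname{avg}_uJ_u\ll T^\eps\DD\big(1+N^2T^{-n^2}\big)M^n .
\]
Inserting these bounds into \eqref{period}, we find
\[
\mathscr S(N)\ll T^\eps\DD^{1/2}\big(1+NT^{-n^2/2}\big)NM^{-n/2}\|V\|_2+T^{-A}.
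\]
Finally $NM^{-n/2}=N^{1/2}T_0^{1/2}T^{n/6}\asymp N^{1/2}T^\kappa$. This proves Theorem \ref{main}.

\section{Proofs of Lemma \ref{lem:local} and Lemma \ref{lem:lattice}}\label{lemmas}

\subsection{Proof of Lemma \ref{lem:local}}

Localized vectors were constructed in the Kirillov model by Nelson \cite{Ne}, and the algebraic step in part (2) goes back to Kostant \cite{Ko}. We give a direct proof of the statements that we need.

(1) Let $p=yk$, with $y=\operatorname{diag}(y_1,\dots,y_n)$ and $y_n=1$. Let $k_1,\dots,k_n$ be the rows of $k$, so that $k_n=e_n$. For $i<j$ let $X=k^{-1}E_{ij}k\in\mathfrak p$. Equivariance under $U$ gives
\[
D_XW(p)=\Big(\frac{y_i}{y_j}\mathbf 1_{j=i+1}-(k_j\tau)\cdot k_i\Big)W(p).
\]
Let $r$ be the largest absolute value of these multipliers. We claim that $d(p)\ll r$, and we may assume that $r$ is small.

Suppose that $k_i=e_i+O(r)$ for all $i\ge j$. Consider the projection of $k_j\tau$ onto the span of $k_1,\dots,k_{j-1}$. By the definition of $r$ it is $(y_{j-1}/y_j)k_{j-1}+O(r)$, and by \eqref{comp} it is $e_{j-1}+O(r)$. Hence $k_{j-1}=e_{j-1}+O(r)$ and $y_{j-1}/y_j=1+O(r)$. The claim follows by descending induction on $j$.

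Thus $d\,|W|\ll\sum_X|D_XW|$ pointwise, where $X$ runs over a basis of $\mathfrak p$. This holds for every smooth equivariant function, so we may iterate it. This proves (1).

(2) Let $\mathcal U$ be the $\mathbb C[\hbar]$-algebra generated by symbols $\widehat X$, linear in $X\in\mathfrak g$, with relations $[\widehat X,\widehat Y]=\hbar\widehat{[X,Y]}$. It acts on $\WW(\pi)$ by $\hbar=1/(iT)$ and $\widehat X=\hbar\pi(X)$. We identify $\mathcal U/\hbar\mathcal U$ with the polynomials in a matrix $\xi$, by sending $\widehat X$ to $\tr(\xi X)$. Let $C_k\in\mathcal U$ be the symmetrization of $\tr\xi^k$. It is central, and by the Harish-Chandra isomorphism it acts by the scalar
\begin{equation}\label{casimir}
\tr\tau^k+O(1/T).
\end{equation}

Grade $\mathcal U$ by giving $\widehat E_{ij}$ the weight $i-j+1$ and $\hbar$ the weight $1$. Let $\mathcal J$ be the right ideal generated by the elements $\widehat E_{ij}-\mathbf 1_{j=i+1}$ with $i<j$. It is homogeneous, and $(ZW)(1)=0$ for $Z\in\mathcal J$. By the Poincar\'e--Birkhoff--Witt theorem, $\mathcal Q=\mathcal U/\mathcal J$ has only nonnegative weights.

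The quotient $\mathcal Q/\hbar\mathcal Q$ is the ring of polynomials on the space of matrices $\xi$ that have ones on the subdiagonal and zeros below it. For such $\xi$,
\[
\det(x-\xi)=x\chi_{n-1}(x)-\sum_{j=1}^n\xi_{jn}\chi_{j-1}(x),
\]
where $\chi_j$ is the characteristic polynomial of the upper left $j\times j$ block. So the last column of $\xi$ is a polynomial in the other columns and in the traces $\tr\xi^k$, $k\le n$. The other columns are the functions $\tr(\xi Y)$ with $Y\in\mathfrak p$.

By induction on the weight, $\mathcal Q$ is therefore spanned over $\mathbb C[\hbar,C_1,\dots,C_n]$ by words in the $\widehat Y$ with $Y\in\mathfrak p$. For each $X$ in a basis of $\mathfrak g$ we obtain a finite identity
\[
\widehat X\equiv\sum_\alpha b_\alpha(\hbar,C_1,\dots,C_n)\,\widehat Y_{\alpha_1}\cdots\widehat Y_{\alpha_k}\pmod{\mathcal J}
\]
with universal polynomials $b_\alpha$. Modulo $\hbar$ it is an identity of functions, which holds in particular at $\xi=\tau$.

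We apply these identities to $(\widehat XW)(p)=(\widehat{pXp^{-1}}\pi(p)W)(1)$ and use \eqref{casimir}. For $W\in\WW(\pi)$, $p\in P$ and $|X|\le1$ this gives a finite sum
\begin{equation}\label{diffop}
D_X^\pi W(p)=\sum_\alpha a_\alpha(p)\,D_{Y_{\alpha_1}}\cdots D_{Y_{\alpha_k}}W(p).
\end{equation}
The functions $a_\alpha$ have bounded derivatives on compact sets, and the coefficient of the empty word satisfies $a_\emptyset(1)=O(1/T)$. Restricting to $p=yk$, we regard the $a_\alpha$ as functions on $U\backslash P$.

Let $\mathcal C$ be the class of $P$-localized functions supported in $\operatorname{supp}\vartheta$. It is stable under $\omega^{-1}D_Y$ for $Y$ in the unit ball of $\mathfrak p$. Since $[D_Y,a]=(Ya)/(iT)$ and $1/T=\omega^3$, it is stable under multiplication by the $a_\alpha$, and it contains $\vartheta W$. It is also stable under multiplication by $\omega^{-1}a_\emptyset$, by part (1) and the bound $a_\emptyset\ll d+\omega$.

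By (K2), the elements of $\mathcal C$ are restrictions of vectors in $\WW(\pi)$. By \eqref{diffop}, the operators $\omega^{-1}D_X^\pi$ preserve $\mathcal C$, so these vectors are $\pi$-localized. The argument for $\sigma$ is the same.

(3) The lower triangular matrices $p\in P$ near $1$ give a chart on $U\backslash P$. In this chart let $W(p)$ be a fixed bump function of $T^{1/2}(p-1)$, normalized so that $\|W\|=1$. For $X\in\mathfrak p$, split $pXp^{-1}$ into its strictly upper triangular part and its lower triangular part.

The first part contributes $\sum_j(pXp^{-1})_{j,j+1}W(p)$ to $\widehat XW(p)$, and this multiplier equals $\tr(\tau X)$ at $p=1$. The second part contributes $1/(iT)$ times a derivative along the chart. So $T^{1/2}D_XW$ has the same form as $W$, with a new bump function whose derivatives are bounded. By iteration $W$ is $P$-localized, and (2) supplies $W_0$.

(4) Substitute $\widehat X=\tr(\tau X)+D_X^\pi$ into $C_k$. The constant term is $\tr\tau^k$, and the linear term is $kD^\pi_{\tau^{k-1}}$. The other terms are words of length at least $2$ with bounded coefficients. So \eqref{casimir} gives $\|D^\pi_{\tau^{k-1}}W\|\ll\omega^2$ for $1\le k\le n$, as required. \qed

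\subsection{Proof of Lemma \ref{lem:lattice}}

We begin with a single subspace $E\subset\A^2$. By its \emph{cosines} we mean the singular values of the projection $(h,k)\mapsto h$ restricted to $E$.

\begin{lemma}\label{lem:linear}
Let $M\ge2$ and $0<\eps<1$. If no cosine of $E$ lies in $(M^{-2},M^{-\eps})$, then
\[
\int_{|s|\le2}\vol\{z\in E:|\sg_M\su_sz|\le1\}\,\mathrm{d}s\ll M^{n\eps}\log M,
\]
uniformly in $E$ and $\chi$.
\end{lemma}

\begin{proof}
Split $E=E_1\oplus E_2$ orthogonally, according to the cosines that are $\ge M^{-\eps}$ and those that are $\le M^{-2}$. Write $z=(h_1,k_1)+(h_2,k_2)$ accordingly.

Let $H_1\subset\A$ be the first projection of $E_1$. This projection has Jacobian at least $M^{-n\eps}$. The second projection of $E_2$ is an isometry up to a bounded factor, and we let $H_2\subset\A$ be the annihilator of its image under $\langle ab\rangle$. Put
\[
p=\dim H_1,\qquad q=\dim H_2=n-\dim E_2 .
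\]

If $|\sg_M\su_sz|\le1$, then $z\ll M$. Hence $h_2\ll1/M$ and $k_1+k_2-sh_1\ll1/M$. Given $h_1$ and $s$, this confines $(h_2,k_2)$ to a set of volume $O(M^{q-n})$. That set is empty unless the linear form $y\mapsto\langle(k_1-sh_1)y\rangle$ on $H_2$ has norm $O(1/M)$.

For fixed $h_1$, the difference of two admissible values of $s$ satisfies the same condition with $k_1=0$. Put $h_1=Mh$ and $\delta=M^{-2}$, and majorize all the cutoffs by Gaussians. The integral in the lemma is then
\begin{equation}\label{bias}
\ll M^{n\eps}M^{p+q-n}B(H_1,H_2),\qquad B(H_1,H_2)=\mathbb E\exp\big(i\langle shy\rangle/\delta\big),
\end{equation}
where $s\in\A$, $h\in H_1$ and $y\in H_2$ are independent standard Gaussian vectors. Indeed, the expectation over $y$ is $\exp(-r^2/2\delta^2)$, where $r$ is the norm of the form $y\mapsto\langle shy\rangle$ on $H_2$.

This formula also shows that $B\le1$, and that $B$ can only increase when $H_2$ is replaced by a subspace. By symmetry the same is true for $H_1$. (This is a real analogue of the monotonicity of analytic rank; see \cite{Lo}.)

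If $p+q\le n$ we are done. Otherwise put $m=\lceil(p+q-n)/2\rceil$, and regard elements of $\A$ as polynomials in $\tau$ of degree less than $n$. By counting dimensions, $H_1$ has an $m$-dimensional subspace $H_1^\circ$ of polynomials of degree less than $n-p+m$. Likewise $H_2$ has an $m$-dimensional subspace $H_2^\circ$ of polynomials of degree less than $n-q+m$.

For $h\in H_1^\circ$ and $y\in H_2^\circ$, the product has degree at most $2n-p-q+2m-2\le n-1$. So no reduction modulo $\chi$ takes place. Since $\R[x]$ has no zero divisors, compactness gives $|hy|\gg|h||y|$. Taking the expectation over $s$ first, we find
\[
B(H_1,H_2)\le B(H_1^\circ,H_2^\circ)\le\mathbb E\exp\big(-c|h|^2|y|^2/\delta^2\big)\ll\delta^m\log(1/\delta)
\]
for some constant $c>0$. As $2m\ge p+q-n$, the lemma follows from \eqref{bias}.
\end{proof}

We now prove Lemma \ref{lem:lattice}, following the scheme of \cite[\S5]{EMM} but with a variable step length. Let $M_0$ be a large constant depending on $n$ and $\eps$, and put $M_{j+1}=M_j^{2/\eps}$ for $0\le j<2n^2$. The $2n^2+1$ intervals $(M_j^{-2},M_j^{-\eps})$ are disjoint.

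Let $\Omega\ge1$ bound the norms of all the maps $(\sg_{M_j}\su_s)^{\pm1}$ with $|s|\le2$, on all exterior powers. With $\alpha_i$ as in the appendix, put
\[
\Psi(\LL)=\sum_{i=0}^{2n}\Omega^{-2i(2n-i)}\alpha_i(\LL).
\]
Then $\Psi\asymp\NN$, with constants depending on $n$ and $\eps$.

Given $\LL$, choose for each $0<i<2n$ a sublattice $L_i$ of rank $i$ and least covolume. The spans of the $L_i$ have at most $2n^2$ cosines in total. So there is a value $M_*$ among the $M_j$ for which Lemma \ref{lem:linear} applies to all of them. Let $g=\sg_{M_*}\su_s$ with $|s|\le2$. For each $i$ there are two possibilities.

\textit{Case 1}: every other primitive sublattice of rank $i$ has covolume at least $\Omega^2\covol L_i$. Then $\alpha_i(g\LL)=1/\covol(gL_i)$. The ratio $\covol L_i/\covol(gL_i)$ is a constant multiple of the volume in Lemma \ref{lem:linear}. Hence
\[
\int_{|s|\le2}\alpha_i(g\LL)\,\mathrm{d}s\ll M_*^{n\eps}(\log M_*)\,\alpha_i(\LL).
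\]

\textit{Case 2}: some other primitive sublattice of rank $i$ has covolume less than $\Omega^2\covol L_i$. By Lemma \ref{lem:app}(4) we have $\alpha_i(\LL)^2\le\Omega^2\alpha_{i-j}(\LL)\alpha_{i+j}(\LL)$ for some $j\ge1$. Since $\alpha_i(g\LL)\le\Omega\alpha_i(\LL)$, it follows that
\[
\Omega^{-2i(2n-i)}\alpha_i(g\LL)\le\Omega^{2-2j^2}\Psi(\LL)\le\Psi(\LL).
\]

The terms $i=0$ and $i=2n$ do not depend on $\LL$. Summing over $i$, we get
\begin{equation}\label{step}
\int_{|s|\le2}\Psi(\sg_{M_*}\su_s\LL)\,\mathrm{d}s\ll M_*^{n\eps}(\log M_*)\,\Psi(\LL),
\end{equation}
with an implied constant that depends only on $n$.

Let $K(M)$ be the supremum over $\LL$ of $\Psi(\LL)^{-1}\int_{|s|\le1}\Psi(\sg_M\su_s\LL)\,\mathrm{d}s$. It is bounded for $1\le M\le\max_jM_j$. For larger $M$ we use the identity
\[
\sg_M\su_{s_1+s_2/M_*^2}=\sg_{M/M_*}\su_{s_2}\,\sg_{M_*}\su_{s_1}.
\]
For each $s_2$ with $|s_2|\le1$, the range $|s_1|\le2$ covers the unit ball. We integrate over $s_2$ and then apply \eqref{step}. If $M_0$ is large enough, this gives
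\[
K(M)\le\max_jM_j^{(n+1)\eps}K(M/M_j).
\]
By induction $K(M)\ll M^{(n+1)\eps}$. Since $\eps$ is arbitrary, the lemma follows. \qed

\section{Proofs of the corollaries}\label{cors}

We use the approximate functional equation \cite[Theorem 5.3]{IK}. As auxiliary function we take $e^{z^2}$ times an even polynomial, equal to $1$ at $0$, that cancels the finitely many poles of the gamma factors in $\operatorname{Re}z\ge\eps$. After a dyadic partition it gives
\begin{equation}\label{afe}
L(\tfrac12,\pi\times\widetilde\sigma)\ll T^\eps\sum_{\substack{N\le C^{1/2}T^\eps\\\text{dyadic}}}\frac1{N^{1/2}}\int_{|y|\le T^\eps}\Big|\sum_m\lambda(m)m^{iy}V_1\Big(\frac mN\Big)\Big|\mathrm{d}y+T^\eps,
\end{equation}
where $V_1$ is a fixed smooth function supported in $[1,2]$. If $\sigma=\pi\otimes|\det|^{ir}$ there is also a polar term, which is negligible when $|r|\ge T^{1/2}$.

\subsection{Proof of Corollary \ref{cor:uniform}}

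If $\DD\ge T^{n/9}$, the claim follows from the convexity bound $C^{1/4}T^\eps$. Suppose that $\DD<T^{n/9}$. If $\sigma=\pi\otimes|\det|^{ir}$, then $\DD\gg(T/(1+|r|))^n$, so $|r|\gg T^{8/9}$ and the polar term can be ignored. It remains to insert Theorem \ref{main} into \eqref{afe}. Finally, $T^\kappa\DD^{1/2}<C^{1/4}$ holds exactly when $\DD<T^{n/9}$.

\subsection{Proof of Corollary \ref{cor:t}}

A unitary twist of $\sigma$ multiplies $\lambda(m)$ by $m^{-it}$ and shifts all the $\mu_k'$ by the same number of modulus $|t|$. After this twist $T\asymp|t|$ and $\DD\asymp1$, so the pointwise bound follows from Corollary \ref{cor:uniform}.

For the mean value put $H=T^{1/3-\eps}$, and let $r\in L^2[0,H]$ have norm $1$. The function
\[
V(x)=V_1(x)\int_0^Hr(y)x^{-iy}\,\mathrm{d}y
\]
satisfies $\|V\|_2\ll1$ and $V^{(j)}\ll H^{j+1/2}$. We apply Theorem \ref{main} to $H^{-1/2}V$. By duality,
\[
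\int_t^{t+H}\Big|\sum_m\lambda(m)m^{-iy}V_1\Big(\frac mN\Big)\Big|^2\mathrm{d}y\ll NT^{2\kappa+\eps}\qquad(N\le T^{n^2/2+\eps}).
\]
The second bound now follows from \eqref{afe}, after covering the range of integration by $O(T^\eps)$ such intervals. Summing over intervals of length $Y^{1/3}$, we also get
\begin{equation}\label{moment}
\int_{-Y}^Y|L(1/2+iy,\pi\times\widetilde\sigma)|^2\,\mathrm{d}y\ll_{\pi,\sigma}Y^{2\kappa+2/3+\eps}\qquad(Y\geq 1).
\end{equation}

\subsection{Proof of Corollary \ref{cor:twist}}

Let $G(s)$ be the Mellin transform of $e(t\varphi(x))V(x)$. By integration by parts it is negligible unless $|\operatorname{Im}s|\asymp t$. By Plancherel's theorem its $L^2$-norm on the line $\operatorname{Re}s=1/2$ is $O(1)$. We write \eqref{twist} as $\frac1{2\pi i}\int L(s,\pi\times\widetilde\sigma)G(s)N^s\,\mathrm{d}s$ and move the contour to that line. A possible pole contributes $O(Nt^{-A})$. The claim follows from Cauchy--Schwarz and \eqref{moment}.

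\subsection{Proof of Corollary \ref{cor:sum}}

Let $w_Y$ be smooth with $0\le w_Y\le1$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+1/Y$, and with $w_Y^{(j)}\ll Y^j$. Its Mellin transform is $O(|s|^{-1}(1+|s|/Y)^{-A})$ on the critical line. A contour shift and \eqref{moment} give
\[
\sum_m\lambda(m)w_Y(m/x)=\mathcal M(x)+O\big(x/Y+x^{1/2}Y^{\kappa-1/6+\eps}\big).
\]
The two error terms balance at
\[
Y=x^{1/(2\kappa+5/3)}=x^{6/(3n^2-n+10)} .
\]
When $\sigma=\pi$ the coefficients are nonnegative, and the corollary follows by comparing the smooth sums at $x$ and at $x/(1+1/Y)$. By that case and \eqref{CS}, for general $\sigma$ we have
\[
\sum_{x<m\le x+x/Y}|\lambda(m)|\ll x^{1+\eps}/Y.
\]
This removes the smoothing and completes the proof.

\appendix

\section{Estimates for lattice points}

Let $\Lambda$ be a lattice in a Euclidean space of dimension $d$. Let $\alpha_i(\Lambda)$ be the reciprocal of the least covolume of a sublattice of rank $i$, with $\alpha_0=1$. Implied constants depend on $d$.

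\begin{lemma}\label{lem:app}
\begin{enumerate}
\item A ball of radius $r\ge1$ contains $O(r^d\NN(\Lambda))$ points of $\Lambda$. In particular, $\NN$ changes by a bounded factor under linear maps that are bounded with bounded inverse.
\item If $\covol\Lambda\asymp1$, then $\NN(\Lambda^*)\asymp\NN(\Lambda)$.
\item We have $\NN(\Lambda)\asymp\max_i\alpha_i(\Lambda)$.
\item For primitive sublattices $L$ and $L'$,
\[
\covol(L\cap L')\covol(L+L')\le\covol(L)\covol(L').
\]
\end{enumerate}
\end{lemma}

For (1), cover the ball by balls of radius $1/2$. It follows that $\NN(\Lambda)\asymp\sum_{x\in\Lambda}e^{-\pi|x|^2}$, and Poisson summation gives (2). For (3), both sides are comparable to $\prod_j\max(1,1/r_j)$, where the $r_j$ are the successive minima, by Minkowski's second theorem. Part (4) is \cite[Lemma 5.6]{EMM}.

\begin{thebibliography}{BGHM}

\bibitem[Ba]{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).

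\bibitem[BR]{BR} J. Bernstein and A. Reznikov, \emph{Subconvexity bounds for triple $L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem[BJN]{BJN} V. Blomer, S. Jana and P. D. Nelson, \emph{The Weyl bound for triple product $L$-functions}, Duke Math. J. 172 (2023).

\bibitem[BGHM]{BGHM} P. Buterus, F. G\"otze, T. Hille and G. Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. 227 (2022).

\bibitem[EMM]{EMM} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).

\bibitem[FI]{FI} J. B. Friedlander and H. Iwaniec, \emph{Summation formulae for coefficients of $L$-functions}, Canad. J. Math. 57 (2005).

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The growth rate of the Dedekind zeta-function on the critical line}, Acta Arith. 49 (1988).

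\bibitem[Hu]{Hu} B. Huang, \emph{On the Rankin--Selberg problem}, Math. Ann. 381 (2021).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[Ja]{Ja} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[Ju]{Ju} M. Jutila, \emph{Lectures on a method in the theory of exponential sums}, Tata Institute, 1987.

\bibitem[Ko]{Ko} B. Kostant, \emph{On Whittaker vectors and representation theory}, Invent. Math. 48 (1978).

\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).

\bibitem[LS]{LS} Y. Lin and Q. Sun, \emph{Analytic twists of $\mathrm{GL}_3\times\mathrm{GL}_2$ automorphic forms}, Int. Math. Res. Not. (2021).

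\bibitem[Lo]{Lo} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019).

\bibitem[Mu1]{Mu1} R. Munshi, \emph{The circle method and bounds for $L$-functions III: $t$-aspect subconvexity for $GL(3)$ $L$-functions}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Mu2]{Mu2} R. Munshi, \emph{Subconvexity for $GL(3)\times GL(2)$ $L$-functions in $t$-aspect}, J. Eur. Math. Soc. 24 (2022).

\bibitem[Ne]{Ne} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem[NV]{NV} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[ST]{ST} K. Soundararajan and J. Thorner, \emph{Weak subconvexity without a Ramanujan hypothesis}, Duke Math. J. 168 (2019).

\bibitem[Wa]{Wa} Z. Wang, \emph{Weyl bounds for $\mathrm{GL}_2\times\mathrm{GL}_2$ Rankin--Selberg $L$-functions via short spectral moments}, arXiv:2610.27804.

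\bibitem[Ya]{Ya} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin--Selberg $L$-functions for $\mathrm{GL}(n+1)\times\mathrm{GL}(n)$}, arXiv:2309.07534.

\end{thebibliography}

\end{document}
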